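\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
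\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Quantum unique ergodicity and decorrelation on $\GL(n)$]{Quantum unique ergodicity and decorrelation on $\SL_n(\Z)\bs\SL_n(\R)$ in the depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a cuspidal newform on $\GL(n)$, $n\ge2$, with trivial central character and level $p^m$, where $p$ is a fixed prime. We prove that the mass of $f$, pushed forward to the non-compact space $\SL_n(\Z)\bs\SL_n(\R)$, equidistributes as $m\to\infty$. We also prove that $f$ decorrelates from all other newforms, uniformly in the second form. The results are unconditional, and the archimedean parameters of $f$ may be exponentially large in a small power of the level.

Uniqueness of the local newvector produces invariance under a $p$-adic group of transvections. Measure rigidity then leaves three obstructions: the cusps, subgroups coming from number fields, and symplectic subgroups. We remove them using Hecke operators at auxiliary primes, without assuming the Ramanujan conjecture.
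\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $n\ge2$, and let $f$ be a cuspidal Hecke--Maass newform on the group $\Gamma_0(q)\subset\SL_n(\Z)$ of matrices with last row congruent to $(0,\dots,0,*)$ modulo $q$. For a bounded continuous function $F$ on $\SL_n(\Z)\bs\SL_n(\R)$, put
\[
\mu_f(F)=\int_{\Gamma_0(q)\bs\SL_n(\R)}F(g)|f(g)|^2\,dg,
\qquad
D_f(F)=\frac{\mu_f(F)}{\mu_f(1)}-\int F,
\]
where the last integral is taken against the invariant probability measure.

The assertion that $D_f(F)\to0$ as $q\to\infty$ is the level aspect of the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS}. For holomorphic forms on $\GL(2)$ it was conjectured by Kowalski, Michel and VanderKam \cite{KMV}. Building on work of Holowinsky and Soundararajan \cite{HS}, it was proved by Nelson \cite{N11} for squarefree $q$ and by Nelson, Pitale and Saha \cite{NPS} for all $q$. The latter paper also covers Maass forms of bounded eigenvalue in the \emph{depth aspect} $q=p^m$, with a power saving. Hu \cite{Hu} allowed test functions of higher level, and Nelson \cite{N18} used measure rigidity to treat principal series newvectors on compact quotients of $\GL_2(\Q_p)$.

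The work on modular curves rests on the triple product formula, which has no counterpart for $n\ge3$. In higher rank, Silberman and Venkatesh \cite{SV} treat the eigenvalue aspect on compact quotients coming from division algebras of prime degree. Brumley, Marshall, Matz and Peterson \cite{BMMP} prove quantum ergodicity, a statement on average over forms, along sequences of compact quotients. We know of no earlier result in the level aspect for individual newforms on $\GL(n)$, $n\ge3$. We settle the depth aspect for every $n$.

\begin{theorem}\label{thm:main}
Fix $n\ge2$ and a prime $p$. There is $\delta=\delta(n)>0$ with the following property. If $f$ runs through Hecke--Maass newforms on $\Gamma_0(p^m)$ with $m\to\infty$ and Laplace eigenvalue at most $\exp(p^{\delta m})$, then $D_f(F)\to0$ for every bounded continuous $F$.
\end{theorem}

We deduce this from a stronger adelic statement. Put $G=\GL_n$ and
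\[
X=G(\Q)\R_{>0}\bs G(\A),
\]
with its invariant probability measure $dx$. By a \emph{newform} we mean a smooth unit vector $\varphi$ in a cuspidal representation $\pi\subset L^2(X)$ which is a newvector at every finite place. Its archimedean component is arbitrary, so cohomological forms are included. Let $q$ be the conductor of $\pi$. Let $p^m$ and $p^{m_0}$ be the $p$-parts of $q$ and of the conductor of the central character. We measure the archimedean complexity by
\[
\cS(\varphi)^2=\|\varphi\|^2+\sum_{a,b}\|\mathbf e_{ab}\varphi\|^2,
\]
where the matrix units $\mathbf e_{ab}\in\mathfrak{gl}_n(\R)$ act by differentiation.

\begin{theorem}\label{thm:refined}
Fix $n\ge2$ and a prime $p$. There is $\beta=\beta(n)>0$ with the following property. Let $\varphi$ run through a sequence of newforms with $q\to\infty$ such that
\begin{enumerate}
\item[(a)] $p^{m-m_0}\ge\log(2q\,\cS(\varphi))^{\beta}$, and
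\item[(b)] each sufficiently large prime divides only finitely many of the conductors $q$.
\end{enumerate}
Then, for every bounded continuous function $F$ on $X$,
\[
\sup_{\varphi'}\Big|\langle F\varphi,\varphi'\rangle-\langle\varphi,\varphi'\rangle\int_XF\,dx\Big|\longrightarrow0,
\]
where the supremum is over all newforms $\varphi'$, of any conductor, central character and archimedean type.
\end{theorem}

The choice $\varphi'=\varphi$ gives equidistribution on the whole adelic quotient. The other choices give decorrelation, which has been studied for holomorphic forms on $\GL(2)$ by means of weak subconvexity \cite{Con,Hua,Wat}.

The rest of this section outlines the argument. Section \ref{sec:local} contains the local statements, at $p$ and at an auxiliary prime $\ell$. In Section \ref{sec:global} we combine them to prove the theorems.

\subsection{A sketch of the proof}
Put $u(t)=1+t\mathbf e_{1n}$ and $U=u(\Q_p)$. We expand $\varphi$ in characters of a small lower triangular subgroup at $p$. A fixed test function does not see the cross terms. Uniqueness of the newvector forces each term to be a translate of one vector $\psi$, which is an eigenvector of a large compact subgroup of $U$. Limits of $|\psi|^2dx$ are therefore $U$-invariant, and Ratner's theorem applies to them. Unipotent invariance has been used in this way for vectors of large weight by Reznikov \cite{Rez}, and in the orbit method by Nelson and Venkatesh \cite{NV}. The vector $\psi$ plays the part of the $p$-adic microlocal lift of \cite{N18}.

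The main difficulty is that $X$ is not compact. Invariance under $U$ does not by itself prevent mass from escaping, or from sitting on orbits of subgroups of rational parabolics. We show that in either event a translate of $\psi$ has mass at a height which is a positive power of $p^{m-m_0}$. We then show that a cusp form has little mass above a power of the \emph{logarithm} of its complexity. As in Soundararajan's work on $\SL_2(\Z)$ \cite{So} and its extension to hyperbolic $4$-manifolds \cite{dFS1}, we compare Fourier coefficients with those whose index is divisible by a prime $\ell$. Along a general maximal parabolic these coefficients are not multiplicative, and the Satake parameters are not known to be bounded independently of $\ell$. What replaces these two facts is a bound, independent of $\ell$, for the \emph{negative} powers of the analogue of the operator $U_\ell$ (Lemma \ref{lem:norm}).

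The remaining subgroups either centralize a number field or are symplectic. The use of Hecke operators to exclude such subgroups goes back to \cite{RS}; see also \cite{SV}. Symplectic groups are too large for the usual amplifier, a difficulty discussed in rank one by de Faveri and Shem-Tov \cite{dFS2}. We overcome it using Oh's bound for matrix coefficients \cite{Oh} and the disjointness of symplectic and Whittaker models \cite{HR}.

\subsection{Further remarks}
Since we use measure classification, we obtain no rate of convergence. The method requires $m-m_0\to\infty$, so it says nothing about squarefree levels or primitive nebentypus.

\section{Local calculations}\label{sec:local}

\subsection{Notation and preliminaries}\label{sec:notation}
Matrices act on the right of row vectors. Implied constants may depend on $n$. We write $K(Q)$ for the principal congruence subgroup of level $Q$, and $K_\ell=G(\Z_\ell)$.

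\subsubsection{Newvectors}
We write elements of $G(\Q_p)$ in blocks of sizes $n-1$ and $1$, and put
\[
\mathbf n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
\bar{\mathbf n}(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad
K'=\begin{pmatrix}\GL_{n-1}(\Z_p)&0\\0&1\end{pmatrix}.
\]
Let $K_1(p^m)\subset G(\Z_p)$ consist of the matrices with last row congruent to $(0,\dots,0,1)$ modulo $p^m$. For an irreducible generic representation, the conductor is the least $p^m$ for which there is a nonzero $K_1(p^m)$-fixed vector. That vector, the newvector, is unique up to scalars \cite{JPSS}.

\subsubsection{Lattices and Hecke polynomials}
Let $V=\Q_\ell^n$ and $\Lambda_0=\Z_\ell^n$. We identify $gK_\ell$ with the lattice $\Lambda_0g^{-1}$. For subspaces $W'\subset W''$ of $V$ and a function $f$ on lattices, put
\[
H_{W''/W'}(T)f(\Lambda)=\sum_{\Lambda'}f(\Lambda')\big(\ell^{-(n-1)/2}T\big)^{\ord_\ell[\Lambda:\Lambda']},
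\]
the sum being over the sublattices $\Lambda'\subset\Lambda$ with
\begin{equation}\label{eq:block}
\Lambda'\cap W'=\Lambda\cap W',\qquad\Lambda'+W''=\Lambda+W''.
\end{equation}
For such $\Lambda'$, the group $\Lambda/\Lambda'$ is the quotient of the two lattices induced on $W''/W'$, and every intermediate lattice again satisfies \eqref{eq:block}. Hence the operators obtained by prescribing the isomorphism type of $\Lambda/\Lambda'$ multiply as in the Hall algebra \cite[Ch.~II, V]{Mac}. In particular they commute. By Tamagawa's identity,
\[
C_{W''/W'}(T):=H_{W''/W'}(T)^{-1}
\]
is a polynomial of degree at most $\dim W''/W'$. Its coefficient at $(-T)^j$ is $\ell^{-j(n-j)/2}$ times the sum over those $\Lambda'$ with $\Lambda/\Lambda'\cong(\Z/\ell)^j$. We call the coefficient with $j=\dim W''/W'$ the \emph{top coefficient}.

Let $W_0\subset W_1\subset W_2$. Inserting the lattice $\Lambda'+\Lambda\cap W_1$ between $\Lambda'$ and $\Lambda$ gives $H_{W_2/W_0}=H_{W_2/W_1}H_{W_1/W_0}$, that is,
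\begin{equation}\label{eq:factor}
C_{W_2/W_0}=C_{W_1/W_0}\,C_{W_2/W_1}.
\end{equation}
Factorizations of this kind are due to Andrianov and Gritsenko \cite{Gr}. The two factors need not commute.

Write $C_{V/0}=\sum c_i(-T)^i$. The $c_i$ are the usual Hecke operators, and $c_nf(\Lambda)=f(\ell\Lambda)$. A Hecke eigenfunction has Satake parameters $\alpha_1,\dots,\alpha_n$ if $C_{V/0}(T)f=\prod(1-\alpha_iT)f$.

Let $W$ have dimension $d$, and let $a_W$ be the top coefficient of $C_{W/0}$. It is a normalized sum over $\ell^{d(n-d)}$ lattices $\Lambda'$, each of which determines $\Lambda=\Lambda'+\ell^{-1}(\Lambda'\cap W)$. Taking adjoints for the counting measure, we find
\begin{equation}\label{eq:isom}
a_Wa_W^*=1,\qquad a_W^*a_W=\Pi_W,
\end{equation}
where $\Pi_Wf(\Lambda)$ is the average of $f(\Lambda(1+y))$ over $y\in\ell^{-1}\Hom(\Lambda/\Lambda\cap W,\Lambda\cap W)$. The top coefficient of $C_{V/W}$ is $c_na_W^*$.

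\subsection{Newvectors and transvections}
Write $e(x)=e^{2\pi ix}$, and let $v_1$ be the first standard column vector of length $n-1$.

\begin{proposition}\label{prop:new}
Let $\varphi$ be the newvector of an irreducible generic unitary representation of $G(\Q_p)$ of conductor $p^m$, whose central character has conductor $p^{m_0}$. Let $1\le k\le(m-m_0)/3$. Decompose $\varphi=\sum_v\varphi_v$ over columns $v\in(\Z/p^k)^{n-1}$, where
\[
\bar{\mathbf n}(p^{m-k}c)\varphi_v=e(cv/p^k)\varphi_v\qquad(c\in\Z_p^{n-1}).
\]
Then $\varphi_v=0$ if $v\equiv0\pmod p$, and $K'$ permutes the other $\varphi_v$ transitively. The vector $\varphi_{v_1}$ is fixed by $K(p^m)$ and is an eigenvector of $u(p^{-k}\Z_p)$.
\end{proposition}

\begin{proof}
Let $J$ be the set of matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with
\[
a\in\GL_{n-1}(\Z_p),\quad b\in p^{-k}\Z_p^{n-1},\quad c\in p^{m-k}\Z_p^{n-1},\quad d\in1+p^{m-2k}\Z_p.
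\]
It is a group, being a diagonal conjugate of $K_1(p^{m-2k})$. Since $m-2k\ge k$, reduction of $(a,p^kb,p^{k-m}c)$ modulo $p^k$ is a homomorphism from $J$ onto
\[
\big((\Z/p^k)^{n-1}\oplus(\Z/p^k)^{n-1}\big)\rtimes\GL_{n-1}(\Z/p^k).
\]
Its kernel contains $K(p^m)$ and is contained in $(1+p^{m-2k}\Z_p)K_1(p^m)$. The kernel therefore fixes $\varphi$ and, being normal, fixes the $J$-span of $\varphi$. So we may write $\varphi_v=\sum_\eta\varphi_{\eta,v}$ over rows $\eta\in(\Z/p^k)^{n-1}$, with
\[
\mathbf n(p^{-k}b)\varphi_{\eta,v}=e(\eta b/p^k)\varphi_{\eta,v}.
\]
The groups $K_1(p^m)$ and $K'$ both have image $\GL_{n-1}(\Z/p^k)$, and an element $a$ of this image sends $\varphi_{\eta,v}$ to $\varphi_{\eta a^{-1},av}$. The sum of the $\varphi_{\eta,v}$ over any one orbit is thus fixed by $K_1(p^m)$. By uniqueness of the newvector, only one orbit occurs. In particular the product $\eta v$ takes a single value $\sigma$.

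Suppose that $v\equiv0\pmod p$ on this orbit. Then $\varphi$ is fixed by $\bar{\mathbf n}(p^{m-1}\Z_p^{n-1})$. Together with $K_1(p^m)$ and the scalars $1+p^{m-1}\Z_p$, this generates $K_1(p^{m-1})$, contrary to the definition of $m$. So the $v$ that occur are primitive, and $K'$ is transitive on primitive vectors. Finally, $u(p^{-k}t)=\mathbf n(p^{-k}tv_1)$ acts on each nonzero $\varphi_{\eta,v_1}$ by $e(t\sigma/p^k)$.
\end{proof}

\subsection{A two-sided recurrence}
The operator $a_W$ is not invertible, but it has natural negative powers.

\begin{lemma}\label{lem:alg}
Let $\mathcal R$ be a $\C$-algebra. Suppose that $C=AB$ in $\mathcal R[T]$, where
\[
A=\sum_{i=0}^da_i(-T)^i,\qquad C=\sum_{i=0}^nc_i(-T)^i,\qquad a_0=c_0=1,\qquad\deg B\le n-d.
\]
Assume that the $a_i$ commute with one another, that the $c_i$ commute with one another, and that $c_n$ is invertible. Let $\cM$ be the span of the products $xy$ with $x\in\C[a_1,\dots,a_d]$ and $y\in\C[c_1,\dots,c_n,c_n^{-1}]$.
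\begin{enumerate}
\item Left multiplication by $a_d$ is bijective on $\cM$. Its inverse is a polynomial, depending only on $d$ and $n$, in the left multiplications by the $a_i$ and the right multiplications by the $c_i$ and $c_n^{-1}$.
\item For $j\in\Z$, let $Z_j\in\cM$ be the image of $1$ under the $j$th power of this bijection. Put $D=\binom nd$ and write
\[
\prod_{|I|=d}\Big(T-\prod_{i\in I}x_i\Big)=\sum_{i=0}^D\gamma_iT^i,
\]
regarding $\gamma_i$ as a polynomial in the elementary symmetric functions of $x_1,\dots,x_n$. Then $\sum_iZ_{j+i}\,\gamma_i(c_1,\dots,c_n)=0$ for all $j\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left and right multiplications in (1) generate a commutative algebra of endomorphisms of $\cM$, for which $1$ is a cyclic vector. Let $\mathsf A(T)$ and $\mathsf C(T)$ be the corresponding polynomials over this algebra. We have $\mathsf A^{-1}\mathsf C\cdot1=B$. The coefficients of $\mathsf B=\mathsf A^{-1}\mathsf C$ in degrees above $n-d$ therefore kill the cyclic vector, so they vanish. Comparing top coefficients in $\mathsf C=\mathsf A\mathsf B$ gives (1). This factorization, now over a commutative ring, is a specialization of $\prod_{i\le n}(1-x_iT)=\prod_{i\le d}(1-x_iT)\prod_{i>d}(1-x_iT)$. Since $x_1\cdots x_d$ is a root of $\sum\gamma_iT^i$, we get (2).
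\end{proof}

The next bound does not depend on the size of the coefficients of the recurrence.

\begin{lemma}\label{lem:interp}
Let $f_{-D},\dots,f_D$ be vectors in a normed space with $\sum_{i=0}^D\gamma_if_{j+i}=0$ for $-D\le j\le0$, where the $\gamma_i\in\C$ are not all zero. If $\|f_j\|\le M$ for $j<0$ and $\|f_j\|\le\delta$ for $j>0$, where $0<\delta\le1$, then
\[
\|f_0\|\le D(M+1)\delta^{1/(D+1)}.
\]
\end{lemma}

\begin{proof}
Put $\eta=\delta^{1/(D+1)}$ and choose $i$ to maximize $|\gamma_i|\eta^i$. Then $f_0=-\sum_{t\ne i}(\gamma_t/\gamma_i)f_{t-i}$. The ratio $|\gamma_t/\gamma_i|$ is at most $\eta$ for $t<i$, and at most $\eta^{-D}$ for $t>i$.
\end{proof}

\subsection{Eigenvectors in induced representations}
We consider two kinds of subgroup $H\subset G(\Q_\ell)$.
\begin{itemize}
\item \textbf{Type 1.} $H$ is the normalizer of an \'etale subalgebra of $M_n(\Q_\ell)$ whose maximal order $O$ preserves $\Lambda_0$ and has no residue field of order $\ell$.
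\item \textbf{Type 2.} $n\ge4$, $\ell$ is odd, and $H$ is the similitude group of an alternating form for which $\Lambda_0$ is self-dual.
\end{itemize}
Call a lattice \emph{good} if it lies in the $H$-orbit of $\Lambda_0$. Let $\chi$ be the indicator function of the good lattices.

\begin{proposition}\label{prop:ind}
Let $\tau$ be a unitary representation of $H$. Let $\Phi\in\Ind_H^{G(\Q_\ell)}\tau$ be a $K_\ell$-fixed Hecke eigenvector whose Satake parameters satisfy $|\alpha_i/\alpha_j|\ne\ell$ for all $i,j$. Then
\[
\|\chi\Phi\|\ll\|(1-\chi)\Phi\|,
\]
with a constant depending only on $n$.
\end{proposition}

\begin{proof}
We regard $\Phi\ne0$ as a $\tau$-valued function on lattices. Let $T_j$ be the sum over the sublattices with cyclic quotient of order $\ell^j$. Their number is $\deg T_j\le2\ell^{j(n-1)}$. The eigenvalue of $T_j$ is $\lambda_j=\ell^{j(n-1)/2}(1-\ell^{-1})^{-1}q_j$, where
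\[
1+\sum_{j\ge1}q_jT^j=\prod_i\frac{1-\alpha_iT/\ell}{1-\alpha_iT}
\]
by \cite[III (2.10), V (3.3)]{Mac}. If $s_i$ denotes the $i$th elementary symmetric function of the $\alpha$'s, this gives $(1-\ell^{-i})|s_i|\le\sum_{j=1}^i|q_j||s_{i-j}|$. By unitarity $|s_n|=1=s_0$, so the maximum of $|s_i|$ is attained at some $i\ge1$. It follows that $|q_j|\ge1/(2n)$ for some $1\le j\le n$. Fix this $j$. We claim that
\begin{equation}\label{eq:gram}
\chi T_j^*\chi=0,\qquad\|T_j^*\chi\Phi\|^2\le(j+1)^2\deg T_j\,\|\chi\Phi\|^2.
\end{equation}
Granting this, the proposition follows from
\[
|\lambda_j|\,\|\chi\Phi\|^2=|\langle(1-\chi)\Phi,T_j^*\chi\Phi\rangle|\le(j+1)(\deg T_j)^{1/2}\|(1-\chi)\Phi\|\,\|\chi\Phi\|.
\]

Let $\Lambda'\subset\Lambda_0$ have cyclic quotient of order $\ell^j$. Since $H$ is transitive on good lattices, \eqref{eq:gram} will follow once we show that $\Lambda'$ is not good and that
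\begin{equation}\label{eq:parents}
\sum_\Lambda|\langle\Phi(\Lambda),\Phi(\Lambda_0)\rangle|\le(j+1)^2\|\Phi(\Lambda_0)\|^2,
\end{equation}
where $\Lambda\supset\Lambda'$ runs over the good lattices with $\Lambda/\Lambda'$ cyclic of order $\ell^j$.

\emph{Type 1.} Good lattices are $O$-stable. For $\Lambda$ as in \eqref{eq:parents}, the $O$-module $\Lambda/\Lambda'O$ is cyclic as a group. It is therefore zero, as $O$ has no residue field of order $\ell$. So $\Lambda=\Lambda'O=\Lambda_0$, and $\Lambda'$ is not good.

\emph{Type 2.} There is an orthogonal decomposition $\Lambda_0=\langle x,y\rangle\oplus\Lambda_1$ with $\Lambda'=\langle\ell^jx,y\rangle\oplus\Lambda_1$. As $\Lambda_1\ne0$, no multiple of the form makes $\Lambda'$ self-dual, so $\Lambda'$ is not good. Each $\Lambda$ in \eqref{eq:parents} has the same volume as $\Lambda_0$, so it is self-dual. It lies between $\Lambda'$ and its dual, and is thus the sum of $\Lambda_1$ and a lattice in the plane of $x$ and $y$. In the tree of that plane, these lattices are at distance $j$ from $\langle\ell^jx,y\rangle$. They are at distances $2i$ from $\langle x,y\rangle$, with $0\le i\le j$, and at most $\ell^i$ of them are at distance $2i$. For those, $\Phi(\Lambda)=\tau(h)\Phi(\Lambda_0)$ with $h$ in the $\Symp_n(\Z_\ell)$-double coset of $\diag(\ell^i,1,\dots,1,\ell^{-i})$.

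The vector $\Phi$ generates an irreducible unramified representation. By the hypothesis on the $\alpha_i$, this is a full principal series, hence generic. By Heumos and Rallis \cite{HR}, an irreducible generic representation has no nonzero $\Symp_n(\Q_\ell)$-invariant functional. So $\Phi(\Lambda_0)$ is orthogonal to the $\Symp_n(\Q_\ell)$-fixed vectors of $\tau$. Oh's theorem \cite[Theorem 1.1]{Oh}, applied with the single long root $2e_1$, says that a spherical unit vector in a unitary representation of $\Symp_n(\Q_\ell)$, $n\ge4$, without fixed vectors has matrix coefficient at $h$ bounded by
\[
\Xi_{\mathrm{PGL}_2}(\diag(\ell^{2i},1))\le(2i+1)\ell^{-i}.
\]
Here $\Xi$ is the Harish-Chandra function. Since $\sum_{i\le j}(2i+1)=(j+1)^2$, we obtain \eqref{eq:parents}.
\end{proof}

\section{Proof of Theorem \ref{thm:refined}}\label{sec:global}

\subsection{Background and notations}
From now on $V=\Q^n$. To $g=g_\infty g_{\mathrm{fin}}\in G(\A)$ we attach the lattice
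\[
\Lambda(g)=\{v\in V:vg_{\mathrm{fin}}\in\widehat\Z^n\},
\]
with the Euclidean norm $\|vg_\infty\|$ rescaled to give covolume one. Its successive minima $\lambda_i$ are functions on $X$, and the sets $\{\lambda_1\ge\eps\}$ are compact. If $W\subset V$ has dimension $d$ and $w$ spans $\wedge^dW$, the covolume of $\Lambda(g)\cap W$ is
\[
\cov_W(g)=|\det g|_\A^{-d/n}\prod_v\|wg_v\|_v,
\]
with the maximum norm at the finite places. Minkowski's theorem gives $\lambda_1(g)\ll\cov_W(g)^{1/d}$.

Put $N_W=1+\Hom(V/W,W)$. The characters of $N_W(\Q)\bs N_W(\A)$ are obtained by composing the standard character of $\Q\bs\A$ with $1+y\mapsto\tr(\xi y)$, for $\xi\in\Hom_\Q(W,V/W)$. We write $f_\xi$ for the corresponding Fourier coefficient of $f$.

The operators of Section \ref{sec:notation} attached to rational subspaces act on right $K_\ell$-invariant functions on $G(\A)$, through the variable $g_\ell K_\ell$. They commute with left translation by any element of $G(\A)$ that stabilizes the subspaces involved.

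For a unit vector $\psi\in L^2(X)$ we write $\mu_\psi=|\psi|^2dx$.

\subsection{Mass in the cusps}

\begin{proposition}\label{prop:cusp}
There is $\kappa=\kappa(n)>0$ with the following property. Let $\psi$ be a smooth $K(Q)$-invariant unit vector in a cuspidal representation, and put $\cL(\psi)=\log(2Q\,\cS(\psi))$. Then, for all $\eps>0$,
\[
\mu_\psi\{\lambda_1<\eps\}\ll\cL(\psi)\,\eps^\kappa.
\]
\end{proposition}

Fix $W\subset V$ of dimension $0<d<n$, with stabilizer $P$, and put $Y=P(\Q)\R_{>0}\bs G(\A)$. For a prime $\ell$, let $Z_j$ be the operators given by Lemma \ref{lem:alg} for $A=C_{W/0}$ and $C=C_{V/0}$. Thus $Z_j=a_W^j$ for $j\ge0$. We postpone the proof of the following lemma to Section \ref{sec:technical}.

\begin{lemma}\label{lem:norm}
For $j\ge1$, the norm of $Z_{-j}$ on $L^2(Y)^{K_\ell}$ is bounded in terms of $n$ and $j$ alone.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cusp}]
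Write $\Lambda=\Lambda(g)$ and $\Lambda_W=\Lambda\cap W$, and put
\[
\gap(g)=\frac{\lambda_1(\Lambda/\Lambda_W)}{\lambda_d(\Lambda_W)},\qquad Y(z)=\{g\in Y:\gap(g)>z\}.
\]
The gap is left $N_W(\A)$-invariant. If it exceeds $1$, then $W$ is the span of the vectors of $\Lambda$ of length at most $\lambda_d(\Lambda)$. Hence $Y(1)$ injects into $X$.

If $\lambda_1<\eps$ with $\eps$ small, then $\lambda_{d+1}/\lambda_d\gg\eps^{-1/n}$ for some $d$, and the span of the first $d$ minima has gap at least $\lambda_{d+1}/\lambda_d-d$. So it suffices to show, for each $d$ and all large $z$, that
\begin{equation}\label{eq:goal}
\|\psi\|^2_{L^2(Y(z))}\ll\cL(\psi)\,z^{-\kappa'}
\end{equation}
for some $\kappa'=\kappa'(n)>0$.

By cuspidality, $\psi=\sum_{\xi\ne0}\psi_\xi$. If $\psi_\xi(g)\ne0$, then $K(Q)$-invariance shows that $Q\xi$ maps $\Lambda_W$ into $\Lambda/\Lambda_W$. For $\ell\nmid Q$, let $\Pi_\ell$ be the projection $\Pi_W$ of \eqref{eq:isom} at $\ell$. It retains exactly those terms $\psi_\xi(g)$ for which this homomorphism is divisible by $\ell$. A nonzero homomorphism $\Lambda_W\to\Lambda/\Lambda_W$ has operator norm at least $\gap(g)$. Write $\|\xi\|_g$ for the operator norm of $\xi$, and $\cS=\cS(\psi)$. On $Y(1)$, the number of primes $\ell\nmid Q$ retaining a given nonzero term is therefore at most
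\[
\log_2(Q\|\xi\|_g)\le\log_2(Q\cS)+\|\xi\|_g^2/\cS^2.
\]
Differentiating $\psi_\xi$ along an orthonormal basis of $g_\infty^{-1}\mathrm{Lie}(N_W)g_\infty$ gives
\[
\|\xi\|_g^2|\psi_\xi(g)|^2\le\sum_{a,b}|(\mathbf e_{ab}\psi)_\xi(g)|^2.
\]
By Parseval's identity and the injectivity of $Y(1)\to X$, we obtain
\begin{equation}\label{eq:few}
\sum_{\ell\nmid Q}\|\Pi_\ell\psi\|^2_{L^2(Y(1))}\ll\cL(\psi).
\end{equation}

Let $D=\binom nd$. By Lemma \ref{lem:alg}(1), there is $r=r(n)$ such that $Z_j$, for $|j|\le D$, involves only lattices whose gap differs from the original one by a factor of at most $\ell^r$. Put $R=z^{1/r}$. We may assume that $\cL(\psi)\le R^{1/2}/4$, since \eqref{eq:goal} is otherwise trivial. Then at least $R^{1/2}/2$ primes $\ell\le R$ do not divide $Q$. By \eqref{eq:few}, one of them satisfies $\|\Pi_\ell\psi\|_{L^2(Y(1))}\le\delta$ with $0<\delta\le1$ and $\delta^2\ll\cL(\psi)R^{-1/2}$.

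For this $\ell$, let $f_j$ be the restriction of $Z_j\psi$ to $Y(z)$. When $|j|\le D$, it depends only on the restriction of $\psi$ to $Y(1)$, which has norm at most one. Lemma \ref{lem:norm} gives $\|f_j\|\ll1$ for $j<0$. For $j>0$ we have $Z_j=a_W^j\Pi_\ell$, so $\|f_j\|\le\delta$ by \eqref{eq:isom}. As $\psi$ is a Hecke eigenfunction at $\ell$, Lemma \ref{lem:alg}(2) gives a recurrence with scalar coefficients for the $f_j$. Lemma \ref{lem:interp} now yields $\|f_0\|\ll\delta^{1/(D+1)}$, which proves \eqref{eq:goal}.
\end{proof}

\subsection{Limit measures}

\begin{definition}\label{def:adm}
A sequence of smooth $K(Q_j)$-invariant unit vectors $\psi_j$ in cuspidal representations is \emph{admissible} if $|\psi_j|$ is invariant under $u(p^{-k_j}\Z_p)$, where
\[
\cL(\psi_j)\,p^{-\kappa k_j/(2n^2)}\to0,
\]
and each sufficiently large prime divides only finitely many $Q_j$.
\end{definition}

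Necessarily $k_j\to\infty$, so every weak limit of the $\mu_{\psi_j}$ is $U$-invariant.

\begin{proposition}\label{prop:limit}
If $(\psi_j)$ is admissible, then every weak limit $\mu$ of the $\mu_{\psi_j}$ is an $\SL_n(\A)$-invariant probability measure.
\end{proposition}

The proof takes up the rest of this subsection. We pass to a subsequence along which $\mu_{\psi_j}\to\mu$. For $s\ge1$, define elements of $G(\Q_p)$ by
\[
h_s=\diag(1,\dots,1,p^s),\qquad h_s'=\diag(p^{-s},1,\dots,1).
\]

\begin{lemma}\label{lem:plucker}
For $0<\dim W<n$ and $g\in G(\A)$,
\[
\min\big(\cov_W(gh_s),\cov_W(gh_s')\big)\le p^{-s/n}\sup_{t\in p^{-2s}\Z_p}\cov_W(gu(t)).
\]
\end{lemma}

\begin{proof}
Let $z=wg_p$ have Pl\"ucker coordinates $z_I$, and let $\rho$ be the supremum of $\|zu(t)\|_p$ over $t\in p^{-2s}\Z_p$. Then $|z_I|\le\rho$ for all $I$, and $|z_I|\le\rho p^{-2s}$ when $1\in I$ and $n\notin I$. If $I$ contains both $1$ and $n$ and $J$ contains neither, the Pl\"ucker relation
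\[
z_Iz_J=\sum_{j\in J\setminus I}\pm z_{(I\setminus\{n\})\cup\{j\}}\,z_{(J\setminus\{j\})\cup\{n\}}
\]
gives $|z_Iz_J|\le\rho^2p^{-2s}$. So either $|z_I|\le\rho p^{-s}$ for all $I$ not containing $n$, or the same holds for all $I$ containing $1$. In the first case $\|zh_s\|_p\le\rho p^{-s}$, while $|\det h_s|_p=p^{-s}$. In the second case $\|zh'_s\|_p\le\rho$, while $|\det h'_s|_p=p^s$. With $d=\dim W$, the factors gained are $p^{-s(n-d)/n}$ and $p^{-sd/n}$ respectively.
\end{proof}

\subsubsection{No escape of mass}
We use the non-divergence theorem of Kleinbock and Tomanov \cite[Theorem 8.3 and Lemma 2.4, arXiv numbering]{KT} in the following form. There is $\alpha>0$ such that, if $B\subset\Q_p$ is a ball and $\sup_{t\in B}\cov_W(gu(t))\ge1/2$ for every nonzero $W\subset V$, then the proportion of $t\in B$ with $\lambda_1(gu(t))<\eps$ is $O_p(\eps^\alpha)$, uniformly in $g$ and $B$.

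Take $s=\lfloor k_j/2\rfloor$ and $B=p^{-2s}\Z_p$. If the hypothesis fails at $x\in X$, then Lemma \ref{lem:plucker} shows that $\lambda_1(xh_s)$ or $\lambda_1(xh_s')$ is $O(p^{-s/n^2})$. The translates $h_s^{-1}\psi_j$ and $h_s'^{-1}\psi_j$ are $K(Q_jp^s)$-invariant. Applying Proposition \ref{prop:cusp} to them, we see that such $x$ have $\mu_{\psi_j}$-measure
\[
\ll(\cL(\psi_j)+s\log p)\,p^{-\kappa s/n^2}\longrightarrow0.
\]
Since $\mu_{\psi_j}$ is $u(B)$-invariant, it follows that
\begin{equation}\label{eq:tight}
\limsup_j\mu_{\psi_j}\{\lambda_1<\eps\}\ll_p\eps^\alpha.
\end{equation}
Thus $\mu$ is a probability measure. The constant in \eqref{eq:tight} is the same for all admissible sequences.

\subsubsection{Reducible subgroups}
For $g\in G(\A)$, let $L(g)$ be the smallest $\Q$-subgroup of $\SL_n$ whose $\Q_p$-points contain $g_pUg_p^{-1}$. It is connected, and $L(\gamma g)=\gamma L(g)\gamma^{-1}$ for $\gamma\in G(\Q)$. For a $\Q$-subgroup $L$, let $X_L$ be the image in $X$ of $\{g:L(g)=L\}$. These countably many Borel sets cover $X$, and each is invariant under $G(\Q_\ell)$ for $\ell\ne p$. We shall show that $\mu(X_L)=0$ unless $L=\SL_n$.

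Suppose first that $L$ preserves a subspace $0\ne W\ne V$. For fixed $s$, the sequences $(h_s^{-1}\psi_j)$ and $(h_s'^{-1}\psi_j)$ are admissible, with $k_j-s$ in place of $k_j$. So \eqref{eq:tight} gives
\[
\mu\{x:\min(\lambda_1(xh_s),\lambda_1(xh_s'))<\eps\}\ll_p\eps^\alpha,
\]
uniformly in $s$. If $L(g)=L$, then $\cov_W(gu(t))$ is independent of $t$, and Lemma \ref{lem:plucker} shows that this minimum tends to zero as $s\to\infty$. By Fatou's lemma, $\mu(X_L)\ll_p\eps^\alpha$ for every $\eps$. Hence $\mu(X_L)=0$.

\subsubsection{Irreducible subgroups}
Now let $L=L(g)\ne\SL_n$ act irreducibly on $V$. Its commutant $E$ is a division algebra. Over $\overline\Q_p$, each constituent of $V$ has multiplicity equal to the Schur index of $E$. As $\mathrm{Lie}(L)\otimes\Q_p$ contains an element of rank one, this index is $1$. So $E$ is a number field.

Suppose that $E\ne\Q$. A transitive permutation group of finite degree greater than one contains an element without fixed points. By Chebotarev's theorem there are then infinitely many $\ell$ below no prime of $E$ of degree one. For all large such $\ell$, the normalizer $H$ of $E\otimes\Q_\ell$ is of Type 1.

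Suppose that $E=\Q$. Then $\mathrm{Lie}(L)\subset\mathfrak{sl}_n$ is absolutely irreducible, hence semisimple. An irreducible semisimple Lie algebra normalized by a transvection is $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$ \cite[Chapter 1]{Ka}. So $n\ge4$ and $L$ is the symplectic group of an alternating form. The form is unique up to scalars and may be taken rational. For all large $\ell$, its similitude group $H$ over $\Q_\ell$ is of Type 2.

In both cases $H$ contains the normalizer of $L$ in $G(\Q)$. Sending the class of $g$, with $L(g)=L$, to $Hg_\ell$ therefore defines a $G(\Q_\ell)$-equivariant Borel map
\[
\rho_\ell:X_L\to H\bs G(\Q_\ell).
\]
Let $X_{L,\ell}$ be the preimage of $H\bs HK_\ell$. Each point of $X_L$ lies in $X_{L,\ell}$ for all but finitely many of our primes $\ell$, so
\begin{equation}\label{eq:mostgood}
\mu(X_L\setminus X_{L,\ell})\to0\qquad(\ell\to\infty).
\end{equation}

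Fix one of these primes, large enough that $\ell\nmid Q_j$ for all large $j$. Let $\Psi=(\psi_j)$ in the Hilbert ultrapower of $L^2(X)$ along a nonprincipal ultrafilter. It is a $K_\ell$-fixed Hecke eigenvector. By Luo, Rudnick and Sarnak \cite{LRS}, the Satake parameters of $\psi_j$ satisfy $|\alpha_i|^{\pm1}\le\ell^{1/2-1/(n^2+1)}$, and so do those of $\Psi$.

Let $\cH$ be the closed span of the vectors $F\cdot g\Psi$ with $F\in C_0(X)$ and $g\in G(\Q_\ell)$. It is separable, and it contains $\Psi$ because $\mu$ is a probability measure. It carries a continuous unitary representation of $G(\Q_\ell)$ and a covariant nondegenerate representation of $C_0(X)$. The latter extends to bounded Borel functions, and $\|1_S\Psi\|^2=\mu(S)$ for Borel sets $S$.

Through $\rho_\ell$, the invariant subspace $1_{X_L}\cH$ carries a system of imprimitivity based on $H\bs G(\Q_\ell)$. By Mackey's imprimitivity theorem it is isomorphic to some $\Ind_H^{G(\Q_\ell)}\tau$, with functions on $H\bs G(\Q_\ell)$ acting by multiplication. The vector $\Phi=1_{X_L}\Psi$ satisfies the same Hecke relations as $\Psi$. Proposition \ref{prop:ind} gives
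\[
\mu(X_{L,\ell})\ll\mu(X_L\setminus X_{L,\ell}),
\]
uniformly in $\ell$. Together with \eqref{eq:mostgood}, this shows that $\mu(X_L)=0$.

\subsubsection{Measure rigidity}
We now know that $L(g)=\SL_n$ for $\mu$-almost every point. Disintegrate $\mu$ along $\det:X\to\widehat\Z^\times$. The fibres are the translates of $\SL_n(\Q)\bs\SL_n(\A)$ by the matrices $\diag(y,1,\dots,1)$, which normalize $U$. So we may assume that $\mu$ is carried by $\SL_n(\Q)\bs\SL_n(\A)$.

Let $K^p$ be a compact open subgroup of the finite adelic points of $\SL_n$ away from $p$. By strong approximation, the quotient by $K^p$ is $\Gamma\bs\SL_n(\R\times\Q_p)$ for an $S$-arithmetic lattice $\Gamma$. We apply the theorem of Ratner \cite{Rat} and Margulis--Tomanov \cite{MT}, in the arithmetic form due to Tomanov \cite[Theorem 2]{To}. It says that every $U$-ergodic probability measure on this space is the homogeneous measure on a closed orbit $\Gamma L'g$. Here $L'$ has finite index in $L(\R\times\Q_p)$ for a $\Q$-subgroup $L$, and $gUg^{-1}\subset L'$.

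For $g'\in L'g$ we have $L(g')\subset L$. So $L=\SL_n$ for almost every ergodic component of the image of $\mu$. Since $\SL_n(\R\times\Q_p)$ has no proper subgroup of finite index, that image is the Haar measure. As $K^p$ was arbitrary, Proposition \ref{prop:limit} follows. \qed

\subsection{Proof of Theorem \ref{thm:refined}, assuming Lemma \ref{lem:norm}}
Choose $\beta>6n^2/\kappa$. We pass to subsequences freely. Let $a\ge1$ be a fixed integer, and put
\[
k=\big\lfloor(m-\max(m_0,a))/3\big\rfloor,\qquad\psi=\varphi_{v_1}/\|\varphi_{v_1}\|,
\]
in the notation of Proposition \ref{prop:new}. Then $\psi$ is $K(q)$-invariant and $\cS(\psi)=\cS(\varphi)$. By (a) and (b), the vectors $\psi$ form an admissible sequence. We may assume that $\mu_\psi\to\mu$, and Proposition \ref{prop:limit} applies to $\mu$.

Let $\varphi'$ be a newform whose exponents at $p$ satisfy $m'=m$ and $m_0'\le\max(m_0,a)$, and define $\psi'$ from it using the same $k$. If $F$ is invariant under the subgroup $K(p^{m-k})$ of $G(\Z_p)$, then $\langle F\varphi_v,\varphi'_{v'}\rangle=0$ for $v\ne v'$. Hence
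\begin{equation}\label{eq:average}
\langle F\varphi,\varphi'\rangle=\int_{K'}\langle F\cdot l\psi,l\psi'\rangle\,dl.
\end{equation}
The functions $F$ that are smooth at $p$ are dense in $C_0(X)$, and each is eventually allowed in \eqref{eq:average}.

Take first $\varphi'=\varphi$. Then $\mu_\varphi$ converges to the average of the $K'$-translates of $\mu$, which is an $\SL_n(\A)$-invariant probability measure. It is also invariant under $\diag(\widehat\Z^\times,1,\dots,1)$, because $\varphi$ is. A finite measure with both invariances is a multiple of $dx$. So $\mu_\varphi\to dx$.

Now let $\varphi'$ run through an arbitrary sequence of newforms. We have $|\langle F\varphi,\varphi'\rangle|^2\le\mu_\varphi(|F|^2)\to\int|F|^2$. By approximation, we may therefore assume that $F$ is invariant under $K(p^a)\subset G(\Z_p)$ for some $a\ge1$, and we use this $a$ above. Subtracting a constant, we may assume that $\int F=0$. We must show that $\langle F\varphi,\varphi'\rangle\to0$, so we may also assume that this number is never zero.

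The two central characters then agree on $1+p^a\Z_p$, so $m_0'\le\max(m_0,a)$. By Proposition \ref{prop:new}, $\varphi$ is orthogonal to every vector fixed by $\bar{\mathbf n}(p^{m-1}\Z_p^{n-1})$. For large $m$ this forces $m'\ge m$. Then $m'-m_0'\to\infty$, and the same argument with the roles exchanged gives $m'=m$. So \eqref{eq:average} applies.

By the Cauchy--Schwarz inequality, the complex measures $\psi\overline{\psi'}\,dx$ are tight, and along a subsequence they converge to $h\mu$ with $h\in L^2(\mu)$. Each transforms by a character of $u(p^{-k}\Z_p)/u(\Z_p)$. After passing to a further subsequence these characters converge, so $h$ is zero or an eigenvector of $U$. By the Howe--Moore theorem, $h$ is fixed by $\SL_n(\Q_p)$. By strong approximation, it is fixed by $\SL_n(\A)$. Now \eqref{eq:average} shows that the tight sequence $\varphi\overline{\varphi'}\,dx$ has an $\SL_n(\A)$-invariant limit. This limit is again invariant under $\diag(\widehat\Z^\times,1,\dots,1)$, so it is a multiple of $dx$ and annihilates $F$. \qed

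\subsection{Deduction of Theorem \ref{thm:main}}
The space $\SL_n(\Z)\bs\SL_n(\R)$ is $X/G(\widehat\Z)$. A Hecke--Maass newform $f$ on $\Gamma_0(p^m)$ with Laplace eigenvalue $\lambda$ gives a newform $\varphi$ with $q=p^m$, $m_0=0$ and $\cS(\varphi)^2\ll1+\lambda$. We have $D_f(F)=\langle F\varphi,\varphi\rangle-\int F$. Condition (b) is clear, and (a) holds for large $m$ if $\delta=1/(2\beta)$. \qed

\subsection{Technical arguments}\label{sec:technical}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
The operator $Z_{-j}$ is a polynomial in Hecke operators whose norms can be positive powers of $\ell$. We decompose $L^2(Y)$ into pieces on which the large operators split off and cancel.

\emph{Step 1: iterated Fourier expansion.} Let $\Delta\subset G(\Q)$ stabilize a subspace $W'$ and contain $N_{W'}(\Q)$. For $f\in L^2(\Delta\R_{>0}\bs G(\A))$, Parseval's identity and unfolding give
\begin{equation}\label{eq:parseval}
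\|f\|^2=\sum_\xi\|f_\xi\|^2_{L^2(\Delta_\xi\R_{>0}\bs G(\A))}.
\end{equation}
Here $\xi$ runs over representatives for the $\Delta$-orbits on $\Hom(W',V/W')$, and $\Delta_\xi$ is the stabilizer.

Apply this first with $\Delta=P(\Q)$ and $W_0=W$, obtaining a frequency $\xi_0$. For $i\le0$, as long as $\xi_i\ne0$, put $W_{i-1}=\ker\xi_i$ and expand along $N_{W_{i-1}}$ to obtain $\xi_{i-1}$. This is allowed: $N_{W_{i-1}}$ acts trivially on $V/W_{i-1}$, so it fixes all the earlier subspaces and frequencies. For the same reason, the new coefficient keeps the earlier equivariance properties. The character given by $\xi_i$ is trivial on $N_{W_{i-1}}\cap N_{W_i}$, so the new coefficient vanishes unless $\im\xi_{i-1}\subset W_i/W_{i-1}$. We keep only such frequencies.

Next, for $i\ge0$, as long as $\xi_i\ne0$, define $W_{i+1}$ by $W_{i+1}/W_i=\im\xi_i$ and expand along $N_{W_{i+1}}$ to obtain $\xi_{i+1}$. This group acts trivially on $W_{i+1}$, so it too fixes all the earlier data.

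The process ends with a flag
\[
W_-=W_{-a}\subset\dots\subset W_0\subset\dots\subset W_b=W_+,\qquad\xi_{-a}=0,\quad\xi_b=0.
\]
Let $\Delta$ be the common stabilizer of all the $W_i$ and $\xi_i$. Let $\cH$ be the space of functions in $L^2(\Delta\R_{>0}\bs G(\A))^{K_\ell}$ that transform under each $N_{W_i}(\A)$ by the character given by $\xi_i$. By \eqref{eq:parseval}, $L^2(Y)^{K_\ell}$ embeds isometrically in an orthogonal sum of such spaces $\cH$. The embedding commutes with $Z_{-j}$, since each $N_{W_i}$ lies in $P$. It suffices to bound $Z_{-j}$ on one $\cH$. This space is preserved by all the operators attached to members of the flag.

\emph{Step 2: the inner blocks.} We claim that, for $-a<i\le b$, the coefficient of $T^\nu$ in $H_{W_i/W_{i-1}}$ has norm at most $\binom{\nu+r-1}{\nu}$, where $r=\dim W_i/W_{i-1}$. Put $t=\dim W_{i-1}$ and $s=\dim V/W_i$.

An $\ell$-adic lattice $\Lambda$ induces a lattice $M$ on $W_i/W_{i-1}$. It also determines a second lattice $M^\circ$ in that space. If $i\le0$, then $\xi_i$ embeds $W_i/W_{i-1}$ in $V/W_i$, and $M^\circ$ is the preimage of the lattice induced on $V/W_i$. If $i>0$, then $M^\circ=\xi_{i-1}(\Lambda\cap W_{i-1})$. In both cases $M^\circ$ is the same for $\Lambda$ and for all the sublattices occurring in $H_{W_i/W_{i-1}}$. Put
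\[
\omega(\Lambda)=\Xi(M,M^\circ)\,[M^\circ:M]^{(t-s)/2},
\]
where $\Xi$ is the Harish-Chandra function of $\GL_r(\Q_\ell)$ and the index is a ratio of volumes. This weight is positive and $\Delta$-invariant.

The function $\Xi$ has all its Satake parameters equal to $1$. So summing $\Xi(\cdot,M^\circ)$ over the sublattices of $M$ of index $\ell^\nu$, or over the superlattices, multiplies it by $\ell^{\nu(r-1)/2}\binom{\nu+r-1}{\nu}$. Subject to \eqref{eq:block}, each such sublattice comes from $\ell^{\nu s}$ sublattices of $\Lambda$, and each such superlattice from $\ell^{\nu t}$ superlattices of $\Lambda$. Since
\[
s+\frac{t-s}2+\frac{r-1}2=t-\frac{t-s}2+\frac{r-1}2=\frac{n-1}2,
\]
both our operator and its adjoint multiply $\omega$ by $\binom{\nu+r-1}{\nu}$. The claim follows from Schur's test.

By inverting these series and using \eqref{eq:factor}, we find that all the coefficients of
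\[
A'=C_{W/W_-}\qquad\text{and}\qquad C'=C_{W_+/W_-}
\]
have norm $O(1)$ on $\cH$.

\emph{Step 3: the outer blocks.} Put $C_-=C_{W_-/0}$ and $C_+=C_{V/W_+}$, so that
\[
C_{W/0}=C_-A',\qquad C_{V/0}=C_-C'C_+.
\]
Functions in $\cH$ are left invariant under $N_{W_-}(\Q_\ell)$ and $N_{W_+}(\Q_\ell)$. They therefore depend on $\Lambda$ only through the three lattices induced on $W_-$, $W_+/W_-$ and $V/W_+$. The polynomial $C_-$ acts on the first of these variables, $A'$ and $C'$ act on the second, and $C_+$ acts on the third. So the coefficients of $C_\pm$ commute with all the operators under consideration. Their top coefficients $z_\pm$ are unitary by \eqref{eq:isom}, because $\Pi_{W_\pm}=1$ on $\cH$. The top coefficient $z_-^{-1}c_nz_+^{-1}$ of $C'$ is then unitary as well.

Apply Lemma \ref{lem:alg} to the factorization $C'=A'C_{W_+/W}$. We obtain a space $\cM'$ and operators $Z'_{-j}\in\cM'$. By part (1) of that lemma and Step 2, $\|Z'_{-j}\|\ll_j1$.

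Let $\mathcal Z$ be the algebra generated by the coefficients of $C_\pm$ and by $z_\pm^{-1}$. The span $\mathcal Z\cM'$ contains the space $\cM$ attached to $C_{W/0}$ and $C_{V/0}$. We have $a_W=z_-a'$, where $a'$ is the top coefficient of $A'$. The inverse in Lemma \ref{lem:alg}(1) commutes with multiplication by $\mathcal Z$, so left multiplication by $a_W$ is injective on $\mathcal Z\cM'$. Both $Z_{-j}$ and $z_-^{-j}Z'_{-j}$ lie in this space, and left multiplication by $a_W^j$ sends both to $1$. Hence
\[
Z_{-j}=z_-^{-j}Z'_{-j}
\]
on $\cH$, and $\|Z_{-j}\|\ll_j1$.
\end{proof}

\end{document}
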